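\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Defocusing NLS with time-dependent coupling]{Blow-up and scattering for defocusing Schr\"odinger equations with a time-dependent coupling}
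\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the energy-subcritical equation
$i\partial_tu+\frac12\Delta u=a(t)|u|^\alpha u$ on $\R^d$ with $a\ge0$,
and show that the defocusing sign does not imply global existence.
Whenever $\alpha>4(1+\gamma)/d$, there are a nonnegative periodic
coefficient of class $C^\gamma$ and an $H^1$ solution that blows up in
finite time. The mass and the $C^\gamma$ norm can both be arbitrarily
small. For $C^1$ coefficients the resulting threshold $8/d$ is sharp in
dimensions one and two, and for radial data in dimension three. Below
it all solutions are global, and for $4/d<\alpha<8/d$ they are bounded
in $H^1$ and scatter. The global bounds are obtained by absorbing the
variation of the energy into Morawetz estimates. The singular solution
is an implosion driven by a sequence of short repulsive pulses.
\end{abstract}

\maketitle

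\section{Introduction}

Global existence for the defocusing, energy-subcritical nonlinear
Schr\"odinger equation rests on conservation of energy. This law is lost
when the coupling varies in time, as it does in a condensate with a
modulated scattering length. Gronwall's inequality is a substitute as
long as the coupling is differentiable and strictly positive. It permits
exponential growth, however, and it gives no information at a zero of
the coupling. One is led to ask whether the repulsive sign alone
prevents singularities.

In this paper we show that it does not. We also determine the power at
which global existence is lost for $C^1$ coefficients in one and two
dimensions. This power is twice the mass-critical one.

\subsection{The equation and the coefficient class}
The Cauchy problem is
\begin{equation}\label{nls}
 i\partial_tu+\tfrac12\Delta u=a(t)|u|^\alpha u,\qquad
 u(0)=u_0\in H^1(\R^d),\qquad 0<\alpha<\frac4{(d-2)_+},
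\end{equation}
with $a$ bounded, continuous and nonnegative. The restriction on
$\alpha$ is in force throughout. Put
\[
 \rho=|u|^2,\qquad \beta=1+\frac\alpha2,\qquad p=\frac{d\alpha}2 .
\]
We use the standard local theory \cite{Kato,Cazenave,CS}. There is a
maximal solution, continuous in $H^1$ and unique in
$L^\infty_{\rm loc}H^1$. Its mass $\|u\|_2^2$ is conserved, and
$\|\nabla u(t)\|_2\to\infty$ at a finite endpoint of its lifespan. On
intervals where $a$ is Lipschitz,
\begin{equation}\label{energy}
 E(t)=\frac12\|\nabla u\|_2^2+\frac{a(t)}\beta\int\rho^\beta\,dx
 \qquad\text{satisfies}\qquad
 E'(t)=\frac{a'(t)}\beta\int\rho^\beta\,dx .
\end{equation}
In particular, a solution cannot blow up at a time near which $a$ is
Lipschitz and positive.

\begin{assumption}\label{ass}
The coefficient $a\ge0$ is bounded and Lipschitz on $\R$. For a given
$\gamma\ge1$ and some $L$, it satisfies $|a'|\le La^{1-1/\gamma}$
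almost everywhere.
\end{assumption}

For $\gamma=1$ the last condition is just the Lipschitz bound. For
$1<\gamma\le2$ it holds, by Taylor's formula, for every nonnegative
function with finite $C^\gamma(\R)$ norm. If $\inf a>0$, it holds for
every $\gamma$.

\subsection{Main results}

\begin{theorem}[Finite-time blow-up]\label{thm:blow}
Let $d\ge1$, $\gamma\ge0$, and
\begin{equation}\label{range}
 \frac{4(1+\gamma)}d<\alpha<\frac4{(d-2)_+}.
\end{equation}
There are a nonnegative $1$-periodic function $a\in C^\gamma(\R)$ and a
radial $u_0\in H^1(\R^d)$ such that the solution of \eqref{nls} blows
up at a finite time $T>0$. The coefficient is smooth and positive on
$[0,T)$. If $\gamma\ge1$, it satisfies Assumption~\ref{ass}. The norms
$\|a\|_{C^\gamma}$ and $\|u_0\|_2$ can be taken arbitrarily small
simultaneously.
\end{theorem}

\begin{theorem}[Global bounds and scattering]\label{thm:global}
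Let Assumption~\ref{ass} hold, and suppose that one of the following
conditions is satisfied:
\begin{enumerate}[\rm(i)]
\item $d=1$ and $\alpha<4(1+\gamma)$;
\item $d=2$ and $\alpha<4$;
\item $d=3$ and $\alpha\le2$;
\item $d=3$, $\alpha<8/3$, and $u_0$ is radial.
\end{enumerate}
Then the solution of \eqref{nls} is global. If in addition
$\alpha>4/d$, then $\sup_t\|u(t)\|_{H^1}<\infty$ and there are
$u_\pm\in H^1$ with
\[
 \lim_{t\to\pm\infty}\|u(t)-e^{it\Delta/2}u_\pm\|_{H^1}=0 .
\]
Global existence also holds for all data when $d=3$ and $\alpha<12/5$.
\end{theorem}

Neither the data nor the coefficient is required to be small in
Theorem~\ref{thm:global}, and $a$ need not be periodic or have a limit.
Taking $\gamma=1$ in both theorems gives the following dichotomy.

\begin{corollary}[Periodic $C^1$ coefficients]\label{cor}
Let $d\in\{1,2\}$. If $\alpha<8/d$, all solutions of \eqref{nls} are
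global for every nonnegative periodic $a\in C^1$. If $\alpha>8/d$, some
such coefficient admits a solution that blows up in finite time. The
same statements hold for radial solutions when $d=3$.
\end{corollary}

\subsection{Examples and the power--regularity tradeoff}
For $c,\lambda>0$, equation \eqref{nls} is preserved by
\begin{equation}\label{scaling}
 u\mapsto c\lambda^{d/2}u(\lambda^2t,\lambda x),\qquad
 a\mapsto c^{-\alpha}\lambda^{2-p}a(\lambda^2t).
\end{equation}
With $c=1$ this fixes the mass and multiplies the $C^\gamma$ seminorm
of $a$ by $\lambda^{2+2\gamma-p}$. The lower bound in \eqref{range}
says that this exponent is negative.

For continuous coefficients, blow-up occurs for every mass-supercritical
and energy-subcritical power in every dimension. This is optimal up to
the endpoint, since for $\alpha<4/d$ the subcritical $L^2$ theory gives
global solutions for any bounded $a$. The cubic equation on $\R^3$
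scatters for every bounded Lipschitz $a\ge0$, but can blow up with
$a\in C^\gamma$ for each $\gamma<1/2$. On the line, the threshold
$4(1+\gamma)$ is sharp in the class of Assumption~\ref{ass} for every
$\gamma\ge1$.

For $C^1$ coefficients we do not decide the endpoint $\alpha=8/d$, the
nonradial range $12/5\le\alpha\le8/3$ in dimension three, or the case
$d\ge4$. No regularity beyond $H^1$ is claimed for the datum in
Theorem~\ref{thm:blow}.

\subsection*{Related work and position of the results}
Cazenave and Scialom \cite{CS} studied \eqref{nls} with
$a(t)=\vartheta(\omega t)$, where $\vartheta$ is periodic and $C^1$.
They proved convergence to the averaged equation as $\omega\to\infty$.
When the averaged solution is global and disperses, they obtained
global existence for $\omega$ large in terms of the datum. This leaves
open the global existence of large solutions at a fixed frequency for a
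coefficient of defocusing sign, which is the question addressed by
Corollary~\ref{cor}. An exponential nonlinearity is treated in
\cite{BDM}. Blow-up with oscillating coefficients that take the
focusing sign is studied in \cite{Ozsari}.

For autonomous defocusing equations, singularities were constructed by
Tao \cite{Tao} for systems and by Merle, Rapha\"el, Rodnianski, and
Szeftel \cite{MRRS} for the scalar equation. Those equations are
energy-supercritical. We know of no earlier blow-up example for
\eqref{nls} with $a\ge0$ in the energy-subcritical range.

Theorem~\ref{thm:global} uses the Morawetz estimate of Lin and Strauss
\cite{LS} and its interaction versions \cite{CKSTT,CGT,PV}. The final
scattering argument is that of Ginibre and Velo \cite{GV}. Absorbing
the variation of an energy into a Morawetz bound is a known technique
on nonstationary backgrounds; see \cite{MST,LT} for wave equations and
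\cite{Cho} for Dirac equations.

Several ingredients of the blow-up proof are also classical. These are
the hydrodynamic WKB formulation \cite{Grenier}, the creation of high
frequencies by a nonlinear phase \cite{CCT}, modulated energies
\cite{LZ}, and Merle's compactness argument backward from the singular
time \cite{Merle}. The core of our profile is a homogeneous implosion
of the type considered by Kidder \cite{Kidder}. The new elements are
the sequence of pulses and the correction scheme of
Section~\ref{sec:correct}, which reaches the exponent given by scaling.

\subsection{Outline of the proof}
The local momentum identity involves $a$ but not $a'$. It therefore
gives spacetime bounds that are linear in $K=1+\sup\|\nabla u\|_2$.
Below the threshold these bounds control the total variation of $E$ by
a power of $K$ less than two, which proves Theorem~\ref{thm:global}.

For blow-up, observe that a short pulse of $a$ changes the fluid
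velocity by a multiple of $-\nabla|u|^\alpha$. Where $|u|^\alpha$ is a
convex quadratic function, the pulse acts as a converging lens. The
core then contracts almost freely and leaves its outer layer behind.
Just before the focus, a second pulse accelerates a smaller core, and
the process repeats. Since the density grows, the pulses can be made
weaker and weaker.

Each contraction amplifies errors in the profile. We correct the large
errors recursively, by adjusting the shape of each lens through a
radial ordinary differential equation. Once the velocity errors decay,
they can be removed by integrating backward in time. This yields
approximate solutions of any order. A relative energy inequality, which
loses only a fixed power of the scale, then produces an exact solution.

Section~\ref{sec:morawetz} proves Theorem~\ref{thm:global}.
Section~\ref{sec:profile} constructs the leading implosion, and
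Section~\ref{sec:correct} corrects it. Section~\ref{sec:exact} proves
Theorem~\ref{thm:blow}.

\section{Morawetz estimates and global bounds}\label{sec:morawetz}

In this section $d\le3$, the interval $I\ni0$ is compact and contained
in the lifespan, and $K=1+\sup_I\|\nabla u\|_2$. Constants may depend
on the mass and on $a$, but not on $I$. Put
$\mathfrak m(t)=\||\nabla|^{(3-d)/2}\rho(t)\|_2^2$.

\begin{lemma}[Morawetz bounds]\label{lem:mor}
One has $\int_I\mathfrak m\,dt\lesssim K$. Moreover,
\begin{equation}\label{mor2}
 \int_I\!\int a\rho^{\beta+1}\lesssim K\quad(d=1),\qquad
 \int_I\!\int_{|x|\le r}\rho\lesssim r^3K\quad(d=3,\ r>0).
\end{equation}
\end{lemma}

\begin{proof}
We recall the argument of \cite{LS,CKSTT,CGT,PV}, to show that it uses
only the sign of $a$. With $j=\im(\bar u\nabla u)$ and
$\mathfrak p=\frac\alpha{\alpha+2}a\rho^\beta\ge0$, one has, in
distributions,
\begin{equation}\label{laws}
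 \partial_t\rho+\dv j=0,\qquad
 \partial_tj+\dv\re(\nabla u\otimes\nabla\bar u)
   -\tfrac14\nabla\Delta\rho+\nabla\mathfrak p=0 .
\end{equation}
Let $w=(r^2+|x|^2)^{1/2}$. The quantity
$\iint\nabla w(x-y)\cdot j(x)\rho(y)$ is $O(K)$, and its time
derivative is
\begin{multline*}
 \iint\nabla^2w(x-y):\bigl[\re(\nabla u\otimes\nabla\bar u)(x)\rho(y)
        -j(x)\otimes j(y)\bigr]\\
 +\iint\Delta w(x-y)\bigl[\tfrac14\nabla\rho(x)\cdot\nabla\rho(y)
        +\mathfrak p(x)\rho(y)\bigr].
\end{multline*}
The first integral is nonnegative by convexity of $w$, symmetry in
$x,y$, and Cauchy--Schwarz. The function $\Delta w=(d-1)/w+r^2/w^3$ is
positive and has positive Fourier transform. As $r\to0$ it tends to
$2\delta_0$ if $d=1$, and to $(d-1)/|x|$ otherwise. Fatou's lemma gives
the first two bounds. For the last one, differentiate
$\int\nabla w\cdot j$ and use $-\Delta^2w=15r^4/w^7$ in dimension
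three.
\end{proof}

Write $S(\sigma)=\int_I\int|u|^{\sigma+2}\,dx\,dt$.

\begin{lemma}[Spacetime bounds]\label{lem:S}
The following estimates hold.
\begin{enumerate}[\rm(a)]
\item $S(6/d)\lesssim K$.
\item $S(8/d)\lesssim K^2$ if $d\le2$, or if $d=3$ and $u$ is radial.
\item $S(4/d)\lesssim K^{3/2}$ if $4/d<\alpha\le6/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $d=1$, the Gagliardo--Nirenberg inequality gives
$\|u\|_\infty^6\lesssim\mathfrak m$ and $\|u\|_\infty^2\lesssim K$.
These imply (a) and (b). If $d=2$, then $\|u\|_8^4\lesssim\mathfrak m$
and $\|u\|_4^2\lesssim K$, and we use
$\|u\|_5^5\le\|u\|_8^4\|u\|_2$ and $\|u\|_6^6\le\|u\|_8^4\|u\|_4^2$.

If $d=3$, then $\mathfrak m=\|u\|_4^4$, which gives (a). A radial
solution satisfies $|u|^2\lesssim\min\{K|x|^{-2},K^2|x|^{-1}\}$. Hence
$|u|^{14/3}\lesssim K|u|^4$ for $|x|\ge1/K$. By \eqref{mor2}, a shell
$|x|\asymp r$ contributes $O((K^2/r)^{4/3}r^3K)$ to $S(8/3)$. Summing
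over dyadic $r\le1/K$ completes (b).

For (c), use $|u|^{\alpha+1}\le\eta|u|^{1+4/d}+C_\eta|u|^{1+6/d}$ with
$\eta$ small. On a subinterval $I'$, the function $|u|^{1+6/d}$ has
$L^1_tL^2_x$ norm $O(\int_{I'}\mathfrak m)$ if $d\le2$. If $d=3$,
H\"older's and Sobolev's inequalities give
\[
 \||u|^3\|_{L^{3/2}_tL^{18/13}_x}
 \lesssim\Bigl(\int_{I'}\mathfrak m\Bigr)^{2/3}K^{1/3}.
\]
Both are dual Strichartz norms. Divide $I$ into $O_\eta(K^{3/2})$
intervals with $\int_{I'}\mathfrak m\le c_\eta K^{-1/2}$. On each of
them the norm $z=\|u\|_{L^{2+4/d}_{t,x}}$ satisfies
$z\le C+C\eta z^{1+4/d}$, with $C$ independent of $\eta$. A continuity
argument gives $z\le2C$, and summation proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Since $a\ge0$, identity \eqref{energy} gives
\begin{equation}\label{absorb}
 K^2\lesssim1+E(0)+\int_I\!\int|a'|\rho^\beta .
\end{equation}
It suffices to bound the last term by a power of $K$ less than two.
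For $4/d<\alpha<8/d$, in cases (i)--(iv), this follows by interpolation
from Lemma~\ref{lem:S}.

Let $d=1$ and $8\le\alpha<4(1+\gamma)$. The set $\{\rho\le1\}$
contributes $O(S(6))=O(K)$. On its complement,
\[
 |a'|\rho^\beta\le L(a\rho^{\beta+1})^{1-1/\gamma}
       (\rho^{\beta+1-\gamma})^{1/\gamma},\qquad
 \rho^{\beta+1-\gamma}\lesssim K^{(\beta-3-\gamma)_+}\rho^4 .
\]
By H\"older's inequality and \eqref{mor2}, this set contributes
$O(K^{1+(\beta-3-\gamma)_+/\gamma})$. The exponent is less than two
because $\beta<3+2\gamma$. In all these cases $K$ is bounded
independently of $I$.

If $\alpha\le4/d$, then $S(\alpha)\lesssim|I|+K$. If $d=3$ and
$2<\alpha<12/5$, interpolation between $L^4_x$ and $L^6_x$ gives
$S(\alpha)\lesssim|I|^{(\alpha-2)/2}K^{5\alpha/2-4}$. In both cases
\eqref{absorb} bounds $K$ on bounded intervals, so the solution is
global.

It remains to prove scattering in cases (i)--(iv) with $\alpha>4/d$.
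The solution is bounded in $H^1$ and Lipschitz in $H^{-1}$, hence
uniformly continuous in $L^{2+6/d}$. By Lemma~\ref{lem:S}(a) and
interpolation, $\|u(t)\|_r\to0$ for $r=\alpha+2$. Let $(q,r)$ be
Schr\"odinger admissible and put $k=\alpha q/(q-2)$. Then $k>q$, and
\[
 \|a|u|^\alpha u\|_{L^{q'}W^{1,r'}}
 \lesssim\|u\|_{L^\infty L^r}^{\alpha(1-q/k)}
          \|u\|_{L^qW^{1,r}}^{1+\alpha q/k}.
\]
Strichartz estimates and a continuity argument for large $|t|$ give
$u\in L^q(\R;W^{1,r})$. The Duhamel integral for $e^{-it\Delta/2}u(t)$
therefore converges in $H^1$ at both time infinities.
\end{proof}

\section{Lagrangian coordinates and the leading implosion}\label{sec:profile}

From now on \eqref{range} holds, so that $p>2+2\gamma$. We place the
singularity at $t=0$ and work with negative times.

\subsection{The Lagrangian equation}
A vector field is called radial if it has the form $z(|y|)y/|y|$. In
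dimension one this means that it is odd. Such a field is a gradient,
and its Jacobian is symmetric, with eigenvalue $z'$ in the radial
direction and $z/|y|$ in the tangential directions.

Let $A_0$ be a positive radial function, fixed below. For a radial
diffeomorphism $X$, let $\nabla_X=(\nabla X)^{-1}\nabla_y$ and
$\Delta_X=\nabla_X\cdot\nabla_X$ be the derivatives with respect to
$x=X(y)$. Define
\[
 \mathcal A(X)=\frac{A_0}{(\det\nabla X)^{1/2}},\qquad
 \cP(X)=\nabla_X\mathcal A^\alpha,\qquad
 \mathcal Q(X)=-\frac12\nabla_X\frac{\Delta_X\mathcal A}{\mathcal A}.
\]
The residual of a time-dependent map is the radial field
\begin{equation}\label{residual}
 \cR(X)=X_{tt}+a(t)\cP(X)+\mathcal Q(X).
\end{equation}
The equation $\cR(X)=0$ is the Lagrangian form of \eqref{nls}; see
Section~\ref{sec:exact}.

\subsection{The profile}
Choose a smooth positive function $g$ on $[0,\infty)$ such that
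$g''<1$ on $(1,\infty)$ and
\begin{align*}
 g(r)&=1+r^2/2&&\text{for }r\le1,\\
 g'(r)/r&=1-e^{-1/(r-1)}&&\text{for $r>1$ close to $1$},\\
 g(r)&=(r^d\log^2r)^{-\alpha/2}&&\text{for large }r.
\end{align*}
This is possible because $g''$ is constrained only from above: the
graph may turn downward and then approach its tail gently. Define
$\varrho(r)$ by $\varrho^d=d\int_0^rg(s)^{2/\alpha}s^{d-1}ds$, and put
\[
 R=\varrho(\infty)<\infty,\qquad \theta=\varrho(1)/R\in(0,1).
\]
Let $W:B(0,R)\to\R^d$ be the inverse of the smooth map
$x\mapsto\varrho(|x|)x/|x|$. Take $A_0$ smooth, equal to one on
$B(0,R)$ and to $|y|^{-d}$ for large $|y|$. Then
$\mathcal A(W)^\alpha=g(|W|)$. Thus we may write
\begin{equation}\label{lens}
 W=\frac y{\psi(y)},\qquad \cP(W)=\varphi W,\qquad
 \varphi=\frac{g'(|W|)}{|W|}.
\end{equation}
Extend $\psi$ and $\varphi$ by zero. We have $\varphi=1$ for
$|y|\le\theta R$ and $\varphi<1$ elsewhere.

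Near $|y|=R$, one has $|W|=\exp(d/(R^d-|y|^d))$. There each derivative
costs only a power of $\log|W|$, and $\varphi=O(|W|^{-p-2})$. Together
with the formula for $g'$ near $r=1$, this shows that $\psi$ and
$\varphi$ are smooth and that, for all $i\ge0$ and $0<\nu<1$,
\begin{equation}\label{flat}
 |\nabla^i\psi|\lesssim_{i,\nu}\psi^{1-\nu},\qquad
 |\nabla^i\varphi|\lesssim_i\psi^2,\qquad
 |\nabla^i(1-\varphi)|\lesssim_{i,\nu}(1-\varphi)^{1-\nu}.
\end{equation}

\begin{lemma}[Absence of caustics]\label{lem:mono}
There is $c_0\in(0,1)$ such that, for $0\le b\le1$ and all small
$\eta>0$, the function $f=(1-b\varphi)/(\psi+\eta)$ satisfies
$f+y\cdot\nabla f\ge c_0f$.
\end{lemma}

\begin{proof}
Both sides are affine in $b$, so it suffices to take $b=0$ and $b=1$.
Since $W$ is a diffeomorphism and $\psi$ decreases near $|y|=R$, we
have $\psi-y\cdot\nabla\psi\ge c\psi$. This proves the case $b=0$.

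Let $b=1$. Then $f=0$ for $|y|\le\theta R$. Just outside this ball
$1-\varphi$ is increasing, and for $|y|$ near or beyond $R$ both
$\varphi$ and $y\cdot\nabla\varphi$ are small. In these two regions the
claim follows from the case $b=0$. The remaining region is a compact
annulus in $\{\theta R<|y|<R\}$. There, at $\eta=0$, the left side
equals $(1-g''(|W|))\,\partial_{|y|}|W|>0$, and we conclude by
continuity in $\eta$.
\end{proof}

\subsection{Scales and pulses}
Fix $0<\epsilon<1/10$ so small that
\begin{equation}\label{eps}
 p-2-8\epsilon>\gamma(2+5\epsilon),
\end{equation}
and put $\delta=\epsilon/4$. With $\ell_0>0$ sufficiently small, define
for $n\ge0$
\[
 \ell_{n+1}=\ell_n^{1+\epsilon},\quad
 \tau_n=\ell_n^{2+3\epsilon},\quad
 s_n=\ell_n^{2+5\epsilon},\quad
 \eta_n=\ell_n^{2\delta},\quad
 q_n=\theta^{2n}\frac{\ell_n^{p+2}}{\tau_n}.
\]
Let $t_n=-\sum_{k\ge n}\tau_k$. The $n$th stage is
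$I_n=[t_n,t_{n+1}]$, and its pulse occupies $I_n^*=[t_n,t_n+s_n]$.
On $I_n$ we have $\tau_{n+1}\le|t|\le2\tau_n$.

Let $\kappa(s)=ce^{-1/(s(1-s))}$ on $(0,1)$ and $\kappa=0$ elsewhere,
with $\int\kappa=1$. Put $\kappa_n(t)=s_n^{-1}\kappa((t-t_n)/s_n)$.
The coefficient is
\begin{equation}\label{coef}
 a(t)=|t|^p+\sum_{n\ge0}q_n\kappa_n(t),\qquad |t|\le|t_0|.
\end{equation}

Define $b_n$ by $b_n=0$ for $t\le t_n$ and
\[
 b_n''=\frac{\kappa_n-\kappa_{n+1}}{\tau_n'},\qquad
 \tau_n'=\tau_n+\frac{s_{n+1}-s_n}2 .
\]
Then $b_n$ is nondecreasing and equals one after $I_{n+1}^*$. Write
$\psi_n(y)=\psi(\theta^{-n}y)$ and
$\varphi_n(y)=\varphi(\theta^{-n}y)$. The leading approximation is
\begin{equation}\label{X0}
 X^0(t,y)=J(t,y)\,y,\qquad J=\sum_{k\ge0}J_k,\qquad
 J_k=\ell_k\frac{1-b_k(t)\varphi_k(y)}{\psi_k(y)+\eta_k}\ge0 .
\end{equation}
We also use the open balls $B_n=B(0,\theta^{n-1/2}R)$. They satisfy
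\[
 \supp\psi_{n+1}=\{\varphi_n=1\}\subset B_{n+1}\Subset\{\psi_n>0\}.
\]

On a subset of $I_n\times\R^d$, the notation $f\prec\Lambda$ means
\[
 |\nabla_y^if|\le C_{i,\nu}\,\ell_n^{-\nu}\Lambda
 \qquad\text{for every $i\ge0$ and $\nu>0$},
\]
with constants independent of $n$. Since $\ell_n$ decays doubly
exponentially, this notation absorbs any factor $C^n$, and in particular
the powers of $\theta^{-n}$ produced by differentiation. A field $F$ is
said to have \emph{order $\mu$} if
\[
 \int_{I_n}\|\nabla_y^iF(t)\|_\infty\,dt\le C_{i,\nu}\,\ell_n^{\mu-\nu}
 \qquad\text{for every $i\ge0$ and $\nu>0$}.
\]
Thus the order measures the velocity error accumulated in one stage.

\begin{lemma}[Bounds for the leading map]\label{lem:J}
The function $J$ is bounded, $\nabla X^0\ge c_0J$, and
$\nabla X^0\prec J$. For $t\in I_n$ and all $k\ge0$,
\begin{equation}\label{lower}
 J\gtrsim\ell_{n+1}+\ell_n\frac{t_{n+1}-t}{\tau_n},\qquad
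 J\gtrsim\ell_k\quad\text{if }y\notin B_{k+1}.
\end{equation}
On $I_n^*\times\supp\psi_n$,
\begin{equation}\label{core}
 J-\frac{\ell_n}{\psi_n+\eta_n}\prec\ell_n^{1+\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Boundedness follows from $J_k\lesssim\ell_k/\eta_k$, and the lower
bound on $\nabla X^0$ follows from Lemma~\ref{lem:mono}. By
\eqref{flat},
\[
 |\nabla^iJ_k|\lesssim\theta^{-ki}\eta_k^{-\nu}
   \frac{\ell_k(1-b_k\varphi_k)^{1-\nu}}{\psi_k+\eta_k}
 \le\theta^{-ki}(\ell_k\eta_k^{-2})^\nu J^{1-\nu}.
\]
The sum over $k$ converges, so $|\nabla^iJ|\lesssim J^{1-\nu}$.

On $I_n$ we have $b_{n+1}=0$ and $1-b_n\gtrsim(t_{n+1}-t)/\tau_n$.
The terms $J_{n+1}$ and $J_n$ therefore give the first bound in
\eqref{lower}. The second holds because $\varphi_k\le1-c$ outside
$B_{k+1}$. Since $J\gtrsim\ell_n^2$ and $\nabla J=0$ for $|y|\ge R$, it
follows that $\nabla X^0\prec J$.

On $I_n^*\times\supp\psi_n$, the terms with $k\le n-2$ vanish. Moreover
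\[
 J_{n-1}\prec\ell_{n-1}\frac{s_n}{\tau_{n-1}}\le\ell_n^{1+2\epsilon},
 \qquad b_n\lesssim\ell_n^{2\epsilon},\qquad
 \sum_{k>n}J_k\prec\frac{\ell_{n+1}}{\eta_{n+1}}\le\ell_n^{1+\delta}.
\]
These bounds and \eqref{flat} prove \eqref{core}.
\end{proof}

In particular, $J\gtrsim\ell_n$ on $I_n^*$, and $|t|\lesssim J$
everywhere. Put $\cB=\mathcal Q+|t|^p\cP$, so that on $I_n$
\[
 \cR(X)=X_{tt}+q_n\kappa_n\cP(X)+\cB(X).
\]
We write $D$ for the differential with respect to $X$.

\begin{lemma}[Pointwise bounds for the forces]\label{lem:force}
Suppose that $\nabla X\ge c_0J/2$, $\nabla X\prec J$, and
$Y_l\prec\Lambda_l$ on a subset of $I_n\times\R^d$. Then on that
subset, for $k=0,1,2$,
\begin{align*}
 D^k\cP(X)[Y_1,\dots,Y_k]&\prec J^{-p-1-k}\Lambda_1\cdots\Lambda_k,\\
 D^k\cB(X)[Y_1,\dots,Y_k]&\prec J^{-3-k}\Lambda_1\cdots\Lambda_k .
\end{align*}
\end{lemma}

\begin{proof}
The expressions $\mathcal Q(X)$ and $(\det\nabla X)^{\alpha/2}\cP(X)$
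are polynomials in $(\nabla X)^{-1}$ and the derivatives of $\nabla X$.
Their coefficients are bounded together with all derivatives. They are
homogeneous in $X$ of degrees $-3$ and $-1$, respectively. Differentiate
them, and use $|(\nabla X)^{-1}|\lesssim J^{-1}$,
$(\det\nabla X)^{-\alpha/2}\lesssim J^{-p}$, and
$|t|\lesssim J\lesssim1$.
\end{proof}

Define $\mu_0=-1-3\epsilon+\delta$, so that
$\tau_n\ell_n^{\mu_0}=\ell_n^{1+\delta}$.

\begin{proposition}\label{prop:lead}
The residual $\cR(X^0)$ has order $\mu_0$.
\end{proposition}

\begin{proof}
The contribution of $\cB(X^0)$ is
$\prec\tau_n\ell_{n+1}^{-3}=\ell_n^{-1}\le\ell_n^{\mu_0}$. On $I_n$,
$n\ge1$,
\[
 X^0_{tt}=\kappa_n(G_{n-1}-G_n),\qquad
 G_n=\frac{\ell_n\varphi_n\,y}{\tau_n'(\psi_n+\eta_n)}
     \prec\frac{\ell_n}{\tau_n}\psi_n .
\]
Here $G_{n-1}\prec\ell_{n-1}/\tau_{n-1}\le\ell_n^{\mu_0}$. It remains
to show that $q_n\cP(X^0)-G_n\prec\ell_n^{\mu_0}$ on $I_n^*$.

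Where $\psi_n\le\ell_n^\delta$, we have
$J\ge J_n\gtrsim\ell_n^{1-\delta}$, and the two terms satisfy this
bound separately. Where $\psi_n\ge\ell_n^\delta$, compare $X^0$ with
\[
 W_n(y)=\ell_n\theta^nW(\theta^{-n}y)=\ell_ny/\psi_n .
\]
By \eqref{core}, $X^0-W_n\prec\ell_n^\delta J$. For large $n$,
Lemma~\ref{lem:force} applies along the segment joining these maps and
gives $q_n(\cP(X^0)-\cP(W_n))\prec\ell_n^{\mu_0}$. Finally,
\eqref{lens} and scaling give $q_n\cP(W_n)=\varphi_nW_n/\tau_n$. By
\eqref{flat}, this differs from $G_n$ by a term
$\prec\eta_n\ell_n/\tau_n\le\ell_n^{\mu_0}$.
\end{proof}

\section{Correction to arbitrary order}\label{sec:correct}

\begin{definition}
A smooth radial map $X$ on $[t_m,0)\times\R^d$, for some $m$, is
\emph{admissible} if
\[
 |\nabla^i(X-X^0)|\le C_iJ^{1+\delta/4}\quad(i\ge0),\qquad
 \sup\frac{|\nabla(X-X^0)|}J<\frac{c_0}2,
\]
and $X_t-X^0_t\prec\ell_n^{\mu_0}$ on $I_n$.
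\end{definition}

Lemma~\ref{lem:force} applies to admissible maps and to their convex
combinations. Each correction below may increase $m$. Only finitely
many corrections will be made.

\subsection{The linearized lens}
Let $\cL=D\cP(W)$, and let $\cL_n$ be the same operator acting in the
variable $\theta^{-n}y$. By scaling,
\begin{equation}\label{Ln}
 q_nD\cP(W_n)=\tau_n^{-1}\cL_n .
\end{equation}
To first order, a displacement $Z$ present during the $n$th pulse
becomes $Z-\cL_nZ$ at the end of the stage. The next lemma inverts this
map.

\begin{lemma}\label{lem:solve}
For every smooth radial field $H$ there is a smooth radial field $Z$,
supported in a fixed compact subset of $B(0,R)$, such that
\[
 Z-\cL Z=H\quad\text{on }B(0,\theta^{1/2}R),\qquad
 \|Z\|_{C^i}+\|\cL Z\|_{C^i}\le C_i\|H\|_{C^i}\quad(i\ge0).
\]
\end{lemma}

\begin{proof}
Use the variable $x=W(y)$ on a large ball, and write $r=|x|$. Let $z$
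and $h$ be the radial components of $Z$ and $H$, and put
$\omega=\dv_xZ$. To first order, the displacement changes $g$ by
$-\frac\alpha2g\omega$ and changes $dr$ by $z'\,dr$. The radial
component of $\cL Z$ is therefore $-\frac\alpha2(g\omega)'-g'z'$. We
solve
\[
 \tfrac\alpha2(g\omega)'=h-z-g'z',\qquad \omega(0)=0,\qquad
 z(r)=r^{1-d}\int_0^rs^{d-1}\omega(s)\,ds .
\]
Since $|z(r)|+|z'(r)|\le C\sup_{[0,r]}|\omega|$, this is a Volterra
equation for $\omega$. Its solution satisfies
$\|Z\|_{C^1}\le C\|H\|_{C^0}$.

As $Z$ is a gradient, $\Delta Z=\nabla\omega$. The equation thus
expresses $\Delta Z$ linearly in $H$, $Z$, and $\nabla Z$, with smooth
coefficients. Interior elliptic estimates give
$\|Z\|_{C^{i+1}}\le C_i\|H\|_{C^i}$ on a smaller ball. Now multiply by
a radial cutoff $\chi$ equal to one for $|y|\le\theta^{1/2}R$. The
bound on $\cL(\chi Z)=\chi(Z-H)+[\cL,\chi]Z$ follows because the
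commutator is a first-order operator.
\end{proof}

\subsection{Residuals of nonpositive order}

\begin{lemma}[Forward correction]\label{lem:forward}
Let $X$ be admissible, and let $F=\cR(X)$ have order
$\mu\in[\mu_0,0]$. Then there is an admissible map whose residual has
order $\mu+\delta/4$.
\end{lemma}

\begin{proof}
\emph{Construction.} Take $m$ large. We define a field $\widetilde Y$
with continuous velocity and with jumps $Z_n$ at the times $t_n$,
$n\ge m$. Start from $\widetilde Y(t_m-)=\widetilde Y_t(t_m)=0$, and on
$I_n$ solve
\[
 \widetilde Y_{tt}=-F-\frac{\kappa_n}{\tau_n-s_n/2}\,\cL_nZ_n,\qquad
 \widetilde Y(t_n+)=\widetilde Y(t_n-)+Z_n .
\]
Put $v_n=\widetilde Y_t(t_n)$ and
$H_n=-\tau_nv_n+\int_{I_n}(t_{n+1}-s)F(s)\,ds$. Since $\kappa$ is
symmetric about $1/2$,
\[
 \widetilde Y(t_{n+1}-)=\widetilde Y(t_n-)+Z_n-\cL_nZ_n-H_n .
\]
Choose $Z_n$ by applying Lemma~\ref{lem:solve} to $H_n$ in the variable
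$\theta^{-n}y$. Then $\psi_n\ge c$ on $\supp Z_n$, and by induction
\begin{equation}\label{reset}
 \widetilde Y(t_n-)=0\quad\text{on }B_n .
\end{equation}

Let $\|\cdot\|_{i,n}$ be the $C^i$ norm in the variable $\theta^{-n}y$.
These norms decrease with $n$, and Lemma~\ref{lem:solve} loses no
derivatives. Hence
\[
 \|v_{n+1}\|_{i,n+1}\le C_i\|v_n\|_{i,n}+C_{i,\nu}\ell_n^{\mu-\nu}.
\]
Since $\mu\le0$, iteration gives, with constants independent of $m$,
\begin{equation}\label{Zbound}
 \widetilde Y_t\prec\ell_n^\mu\ \text{ on }I_n,\qquad
 Z_n,\ \cL_nZ_n\prec\tau_n\ell_n^\mu\le\ell_n^{1+\delta}.
\end{equation}

To remove the jumps, let $\zeta$ be smooth, zero on $[0,1/2]$ and one
near $1$. On $I_n$ put
\[
 Y=\widetilde Y+\zeta_nZ_{n+1},\qquad
 \zeta_n(t)=\zeta((t-t_n)/\tau_n).
\]
Then $Y$ is smooth on $[t_m,0)\times\R^d$. By \eqref{Zbound},
\begin{equation}\label{Znext}
 Z_{n+1}\prec(\tau_n\ell_n^\mu)^{1+\epsilon}
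        \le\tau_n\ell_n^{\mu+\epsilon}.
\end{equation}
In particular $Y_t\prec\ell_n^\mu\le\ell_n^{\mu_0}$.

\emph{Admissibility.} Let $t\in I_n$. If $y\in B_{n+1}$, integrate
$\widetilde Y_t$ backward from $t_{n+1}$. By \eqref{reset},
\eqref{Zbound}, and \eqref{lower},
\[
 Y\prec(t_{n+1}-t)\ell_n^\mu+\ell_{n+1}^{1+\delta}
   \lesssim\ell_n^\delta J .
\]
If $y\notin B_{n+1}$, let $k\in[m,n]$ be the least index with
$y\notin B_{k+1}$. Then $\widetilde Y(t_k-)$ vanishes near $y$. Summing
\eqref{Zbound} over the stages from $k$ to $n$ gives
\begin{equation}\label{outer}
 |\nabla^iY|\le C_{i,\nu}\tau_k\ell_k^{\mu-\nu},\qquad J\gtrsim\ell_k .
\end{equation}
In both cases $|\nabla^iY|\le C_i\ell_m^{\delta/4}J^{1+\delta/4}$,
where we use $J\gtrsim\ell_n^2$ in the first case. Thus $X+Y$ is
admissible when $m$ is large.

\emph{The new residual.} On $I_n$, $n>m$,
\begin{align*}
 \cR(X+Y)={}&\zeta_n''Z_{n+1}+\bigl[\cB(X+Y)-\cB(X)\bigr]\\
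 &+\kappa_n\Bigl[q_n\int_0^1D\cP(X+\sigma Y)[Y]\,d\sigma
       -\frac{\cL_nZ_n}{\tau_n-s_n/2}\Bigr].
\end{align*}
The first term has order $\mu+\epsilon$ by \eqref{Znext}. We estimate
the two brackets with Lemma~\ref{lem:force}. The first is integrated
over a time $\tau_n$, and the second against the unit mass $\kappa_n$.

Suppose $y\notin B_n$. Then $Z_n$ vanishes near $y$, and \eqref{outer}
holds with $k<n$. We have $\ell_k^\mu\le\ell_n^\mu$ and
$\ell_n/\ell_k\le\ell_n^{\epsilon/(1+\epsilon)}$. The two contributions
are therefore bounded, in the sense of $\prec$, by
\[
 \tau_n\ell_k^{-4}\tau_k\ell_k^\mu\le\ell_n^{\mu+3\epsilon},\qquad
 q_n\ell_k^{-p-2}\tau_k\ell_k^\mu
 \le(\ell_n/\ell_k)^{p-3\epsilon}\ell_n^\mu\le\ell_n^{\mu+\epsilon}.
\]

Suppose $y\in B_n$. By \eqref{reset}, $Y\prec\tau_n\ell_n^\mu$, so the
first bracket contributes
$\tau_n^2\ell_{n+1}^{-4}\ell_n^\mu=\ell_n^{\mu+2\epsilon}$. On $I_n^*$
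we have $Y-Z_n\prec s_n\ell_n^\mu$ and $J\gtrsim\ell_n$. Replacing the
argument $[Y]$ by $[Z_n]$ in the second bracket therefore costs
$q_n\ell_n^{-p-2}s_n\ell_n^\mu\le\ell_n^{\mu+2\epsilon}$.

On $I_n^*\times\supp Z_n$, admissibility and \eqref{core} give
$J\asymp\ell_n$ and $X+\sigma Y-W_n\prec\ell_n^{1+\delta/4}$. By the
bound for $D^2\cP$, replacing $X+\sigma Y$ by $W_n$ costs
$\ell_n^{\mu+\delta/4}$. By \eqref{Ln}, what remains is
\[
 \Bigl(\frac1{\tau_n}-\frac1{\tau_n-s_n/2}\Bigr)\cL_nZ_n
 \prec\ell_n^{\mu+2\epsilon}.
\]
Every term thus has order at least $\mu+\delta/4$.
\end{proof}

\subsection{Residuals of positive order}
For $\mu>0$, an error of size $\ell_n^\mu$ improves when it is moved to
the preceding stage, because $\ell_n^\mu=\ell_{n-1}^{\mu+\epsilon\mu}$.

\begin{lemma}[Backward correction]\label{lem:backward}
Let $X$ be admissible, and let $\cR(X)$ have order $\mu>0$. Then there
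is an admissible map whose residual has order
$\mu'=\mu+\epsilon\min\{\mu,1\}$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, zero on $(-\infty,-1]$ and one on
$[-1/2,\infty)$. Given a smooth radial field $G$ of order $\mu$, set
\[
 Y=\sum_{n\ge m}Y_n,\qquad
 Y_n(t)=-\chi\Bigl(\frac{t-t_n}{\tau_n}\Bigr)
          \int_{I_n}(s-t)_+G(s)\,ds .
\]
The field $Y_n$ is supported in $[t_n-\tau_n,t_{n+1}]$, so it vanishes
during every pulse except the $n$th. Its second time derivative is
$-\mathbf 1_{I_n}G$ plus a smooth term supported in $I_{n-1}$. The
$L^1_t$ norm of the latter is $\prec\ell_n^\mu$. Hence $Y$ is smooth,
and $Y_{tt}+G$ has order $\mu+\epsilon\mu$.

On $I_n$ we have $Y\prec\tau_n\ell_n^\mu$ and $Y_t\prec\ell_n^\mu$.
Since $J\gtrsim\ell_n^{1+\epsilon}$, the map $X+Y$ is admissible after
increasing $m$. As before, $\cB(X+Y)-\cB(X)$ has order $\mu+2\epsilon$.
Modulo fields of order $\mu'$, therefore,
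\[
 \cR(X+Y)\equiv\cR(X)-G+G',\qquad
 G'=\sum_nq_n\kappa_n\bigl(\cP(X+Y)-\cP(X)\bigr).
\]
The field $G'$ is supported in the pulses, and it has order $\mu$ by
Lemma~\ref{lem:force}. If $G$ is itself supported in the pulses, then
$Y\prec s_n\ell_n^\mu$ on $I_n^*$, and $G'$ has order $\mu+2\epsilon$.
Apply the construction to $X$ with $G=\cR(X)$, and then to $X+Y$ with
the resulting $G'$ in place of $G$.
\end{proof}

\begin{proposition}\label{prop:approx}
For every $N$ there is an admissible map whose residual has order $N$.
\end{proposition}

\begin{proof}
Start from Proposition~\ref{prop:lead}. Finitely many applications of
Lemma~\ref{lem:forward} make the order positive. Finitely many
applications of Lemma~\ref{lem:backward} then make it at least $N$.
\end{proof}

\section{Relative energy and blow-up}\label{sec:exact}

\subsection{The approximate wave function}
Let $X$ be admissible. Each $X(t,\cdot)$ is a radial diffeomorphism of
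$\R^d$. Define $A$ and $V$ by
\[
 A(t,X)=\mathcal A(X),\qquad V(t,X)=X_t .
\]
Then $\partial_tA^2+\dv(A^2V)=0$ and $\|A(t)\|_2=\|A_0\|_2$. On compact
time intervals, $A$, $V$, and $\nabla\log A$ are bounded together with
all derivatives. Write the radial field $V$ as $\nabla\phi$ with
$\phi(t,0)=0$. The function $U=Ae^{i\phi}$ takes values in $H^1$ and
satisfies
\begin{equation}\label{U}
 iU_t+\tfrac12\Delta U=(aA^\alpha-h)U,\qquad
 h=\phi_t+\tfrac12|V|^2+aA^\alpha-\frac{\Delta A}{2A}.
\end{equation}
The function $h$ is real, and $(\nabla h)(t,X)=\cR(X)$ by
\eqref{residual}.

For an $H^1$ solution $u$ of \eqref{nls}, put $v=u/U$ and
\[
 \cH=\int\Bigl(\tfrac12A^2|\nabla v|^2+aA^{2\beta}\Pi(|v|^2)\Bigr)dx,
 \qquad \Pi(z)=\frac{z^\beta-1}\beta-(z-1).
\]
Since $\Pi(s^2)\ge c|s-1|^{2\beta}$ for $s\ge0$,
\begin{equation}\label{coercive}
 \cH\ge\frac12\Bigl\|\nabla u-\frac{\nabla U}Uu\Bigr\|_2^2
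     +c\,a(t)\bigl\||u|-A\bigr\|_{2\beta}^{2\beta}.
\end{equation}

\begin{lemma}[Relative energy]\label{lem:rel}
With $\Theta=C_{d,\alpha}\|\nabla V\|_\infty+|a'|/a$, one has
\[
 |\cH'|\le\Theta\cH+\|\cR(X)\|_\infty\|u\|_2\sqrt{2\cH}.
\]
\end{lemma}

\begin{proof}
Let $D_t=\partial_t+V\cdot\nabla$. By \eqref{U},
\[
 iD_tv=\mathcal Mv+hv,\qquad
 \mathcal Mv=-\frac{\dv(A^2\nabla v)}{2A^2}+aA^\alpha\Pi'(|v|^2)v .
\]
The measure $A^2dx$ is transported by $V$. Also
$D_tA^\alpha=-\frac\alpha2A^\alpha\dv V$ and
$D_t\nabla v=\nabla D_tv-(\nabla V)\nabla v$. In $\cH'$, the terms
containing $D_tv$ add up to
\[
 2\re\int A^2\,\overline{\mathcal Mv}\,D_tv
 =2\re\int A^2\,\overline{\mathcal Mv}\,(-ihv).
\]
Integrating this by parts, we obtain
\begin{align*}
 \cH'={}&-\int A^2\,\nabla V:\re(\nabla v\otimes\nabla\bar v)
  +\int\bigl(a'-\tfrac\alpha2a\dv V\bigr)A^{2\beta}\Pi(|v|^2)\\
 &-\int A^2\,\nabla h\cdot\im(\bar v\nabla v).
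\end{align*}
The inequality follows from Cauchy--Schwarz.

To justify the identity at the $H^1$ level, expand
\[
 \cH=E-\int V\cdot j
  +\int\Bigl(\tfrac12|V|^2+\frac{\Delta A}{2A}-aA^\alpha\Bigr)\rho
  +a\Bigl(1-\frac1\beta\Bigr)\int A^{2\beta}.
\]
The coefficients of $j$ and $\rho$ are smooth and bounded, with bounded
derivatives. Thus \eqref{energy} and \eqref{laws} express $\cH'$ as a
continuous functional of $u(t)\in H^1$. By the computation above and
density, this functional is the one displayed.
\end{proof}

\begin{lemma}[Polynomial loss]\label{lem:loss}
There is $\Gamma$, independent of the admissible map $X$, such that
\[
 \exp\int_{t_m}^{t_{n+1}}\Theta\,dt\le C_X\,\ell_n^{-\Gamma}
 \qquad(n\ge m).
\]
\end{lemma}

\begin{proof}
Since $\sum_{k\le n}\log(1/\ell_k)\le(1+\epsilon^{-1})\log(1/\ell_n)$,
it suffices to prove $\int_{I_n}\Theta\le C\log(1/\ell_n)$ for large
$n$, with $C$ independent of $X$. On $I_n$,
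\[
 \frac{|a'|}a\le\frac p{|t|}
   +\frac{q_n|\kappa_n'|}{\tau_{n+1}^p+q_n\kappa_n}.
\]
The function $q_n\kappa_n$ is bounded and has two intervals of
monotonicity, so this term obeys the required bound.

Next, $(\nabla V)(t,X)=\nabla X_t(\nabla X)^{-1}$. The Jacobians of
radial fields are simultaneously diagonal, and
$\nabla X\ge\frac12\nabla X^0$. By Lemma~\ref{lem:mono} and
\eqref{flat}, each eigenvalue of $\nabla X^0$ has the form
\[
 \lambda=\sum_k\bigl((1-b_k)e_k(y)+b_k\tilde e_k(y)\bigr),\qquad
 0\le e_k,\tilde e_k\le C .
\]
On $I_n$ only $b_{n-1}$ and $b_n$ vary, and $\lambda\gtrsim\ell_{n+1}$.
Hence
\[
 \frac{|\partial_t\lambda|}\lambda\le\sum_{k=n-1}^nb_k'
   \min\Bigl\{\frac1{b_k}+\frac1{1-b_k},\ \frac C{\ell_{n+1}}\Bigr\}.
\]
The right side does not depend on $y$ or $X$, and its integral is
$O(\log(1/\ell_n))$. Finally, by admissibility and \eqref{lower}, the
contribution of $X_t-X_t^0$ is at most
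\[
 C_X\ell_n^{\mu_0-\delta/2}\int_{I_n}
   \frac{dt}{\ell_{n+1}+\ell_n(t_{n+1}-t)/\tau_n}
 \lesssim C_X\ell_n^{\delta/2}\log(1/\ell_n),
\]
which tends to zero.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Theorem~\ref{thm:blow}]
We first check the regularity of \eqref{coef}. The $n$th pulse has
width $s_n$ and height $O(q_n/s_n)$. By \eqref{eps},
\[
 q_n/s_n\le\ell_n^{p-2-8\epsilon}=s_n^{\gamma'}
 \qquad\text{for some }\gamma'>\gamma .
\]
The series therefore converges in $C^\gamma$. Also $|t|^p\in C^\gamma$
locally, since $p>\gamma$. If $\gamma\ge1$, the inequality
$|\kappa'|\le C\kappa^{1-1/\gamma}$ and the same bound on the heights
give $|a'|\le Ca^{1-1/\gamma}$. Extend $a$ to a $1$-periodic function
that is smooth and positive away from the integers.

Take $\Gamma$ from Lemma~\ref{lem:loss}, and then take $X$ from
Proposition~\ref{prop:approx} with $N=\Gamma+2p+1$. For $k>m$, let
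$u_k$ solve the equation in \eqref{nls} with $u_k(t_k)=U(t_k)$. This
radial solution exists on $[t_m,t_k]$, because $a$ is smooth and
positive there. It has mass $\|A_0\|_2^2$, and its relative energy
$\cH_k$ vanishes at $t_k$. Apply Gronwall's inequality backward in
time. By Lemmas~\ref{lem:rel} and \ref{lem:loss},
\[
 \cH_k(t)^{1/2}\lesssim\sum_{l\ge n}\ell_l^{-\Gamma}\ell_l^{N-1}
   \lesssim\ell_n^{2p},\qquad t\in I_n,\quad m\le n<k,
\]
uniformly in $k$. On $I_n$ we have $a\ge\tau_{n+1}^p\ge\ell_n^{3p}$.
Thus \eqref{coercive} gives
\begin{equation}\label{close}
 \bigl\||u_k(t)|-A(t)\bigr\|_{2\beta}^{2\beta}\lesssim\ell_n^{p},
 \qquad t\in I_n .
\end{equation}

By \eqref{coercive}, the $u_k$ are also bounded in $H^1$ on each
compact subinterval of $[t_m,0)$. The equation then bounds
$\partial_tu_k$ in $H^{-1}$. Since $2\beta$ is Sobolev subcritical, a
subsequence converges in $L^{2\beta}_{\rm loc}$, locally uniformly in
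time. The limit $u$ lies in $L^\infty_{\rm loc}([t_m,0);H^1)$ and
solves the equation. By uniqueness it is the $H^1$ solution with radial
datum $u(t_m)$. Fatou's lemma shows that $u$ satisfies \eqref{close}.

For $t=t_n$ with $n$ large and $|y|\le\theta^{n+1}R$, admissibility and
\eqref{core} give $\det\nabla X\asymp\ell_n^d$. Consequently
\[
 \|A(t_n)\|_{2\beta}^{2\beta}=\int A_0^2\,\mathcal A(X)^\alpha\,dy
 \gtrsim\theta^{nd}\ell_n^{-p}\longrightarrow\infty .
\]
By \eqref{close} and Sobolev's inequality,
$\|u(t_n)\|_{H^1}\to\infty$. Hence $u$ blows up at $t=0$.

Translate time so that $t_m$ becomes the initial time. Finally, apply
\eqref{scaling}, choosing first $c$ small and then $\lambda^2$ a large
integer. Since $2+2\gamma-p<0$, this makes both the mass and
$\|a\|_{C^\gamma}$ as small as desired, and it preserves the other
assertions.
\end{proof}

\end{document}
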